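\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Mbar}{\overline{M}_0}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ev}{ev}
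\setlist[enumerate,1]{label=\textup{(\alph*)},leftmargin=*,itemsep=2pt}

\title[The canonical zero-cycle of a hyper-K\"ahler manifold]{Vanishing criterion for products of divisors\\ and zero-cycles on hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J42 (Primary); 14C15, 14C25 (Secondary)}
\keywords{Chow rings, Weak splitting property, Uniruled divisors, Lagrangian fibrations}

\begin{document}
\begin{abstract}
We prove that a uniruled divisor on a very general deformation of a polarized hyper-K\"ahler manifold forces a relation among the divisors of the manifold itself. We deduce Beauville's weak splitting conjecture for zero-cycles: on a projective hyper-K\"ahler manifold of any deformation type with $b_2\ne4$, all top-degree products of divisors are multiples of a single zero-cycle.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

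Let $X$ be a complex projective hyper-K\"ahler manifold of dimension $2n$. Thus, $X$ is simply connected and $\rH^{2,0}(X)$ is spanned by a symplectic form $\sigma$. We write $q$ for the Beauville--Bogomolov--Fujiki form and regard $\Pic(X)$ as a sublattice of $\rH^2(X,\ZZ)$. If $h,\alpha\in\Pic(X)$ are orthogonal, the Fujiki relation says that the zero-cycle $h\cdot\alpha^{2n-1}$ has degree zero. The group $\CH_0(X)$ is torsion-free by \cite{Roitman}, but its degree-zero part is infinite-dimensional.

The following criterion shows that this zero-cycle can be controlled by deformations of $X$ on which $\alpha$ is no longer algebraic.

\begin{theorem}\label{thm:criterion}
Let $h\in\Pic(X)$ be ample. Suppose that $(X,h)$ is a fiber of a polarized family of hyper-K\"ahler manifolds over a smooth connected algebraic curve, whose very general fiber
\begin{enumerate}[label=\textup{(\roman*)}]
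\item has Picard number one, and
\item contains a uniruled divisor.
\end{enumerate}
Then $h\cdot\alpha^{2n-1}=0$ in $\CH_0(X)$ for every $\alpha\in\Pic(X)$ with $q(h,\alpha)=0$.
\end{theorem}

The rational curves in (ii) specialize to a family $\cU_0\to\cM_0$ of genus zero curves in $X$, with $\dim(\cM_0)=2n-2$, which sweeps out a multiple of $h$. If the pullback of $\alpha$ to $\cU_0$ came from $\cM_0$, its $(2n-1)$-st power would vanish for dimension reasons. This need not be the case, because the limit curves break into components on which $\alpha$ has nonzero degree.

In Lemma~\ref{lem:correction}, we cancel these degrees by a Cartier divisor on the total space of the family of curves. By (i), this divisor is supported on the special fiber $\cU_0$. Its intersection with the whole cycle $[\cU_0]$ is therefore zero, so the correction does not change the zero-cycle we want to compute.

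\subsection{The canonical zero-cycle}

Beauville's weak splitting conjecture \cite{Beauville} predicts that the cycle class map is injective on the subring of $\CH^*(X)_\QQ$ generated by divisors. Theorem~\ref{thm:criterion} gives access to its top degree.

In Proposition~\ref{prop:uniruled}, we verify (i) and (ii) for every ample class when $b_2(X)\ge5$. We deform $(X,h)$ to a manifold with two transverse Lagrangian fibrations and assemble rational curves from their singular fibers into a tree whose class is dual to a multiple of $h$. Letting $h$ vary, we obtain in Section~\ref{sec:zero-cycles}:

\begin{theorem}\label{thm:main}
Let $X$ be a projective hyper-K\"ahler manifold of dimension $2n$ with $b_2(X)\ne4$. There is a unique class $o_X\in\CH_0(X)$ of degree one such that
\[D_1\cdots D_{2n}=\deg(D_1\cdots D_{2n})\,o_X\qquad\text{for all }D_1,\dots,D_{2n}\in\Pic(X).\]
\end{theorem}

For K3 surfaces, this is due to Beauville and Voisin \cite{BV}. The full conjecture is known for varieties of lines on cubic fourfolds \cite{Voisin2008}, generalized Kummer varieties \cite{Fu}, and Hilbert schemes of points on K3 surfaces \cite{MN}. These proofs use the specific geometry of the manifolds and do not pass to their deformations. The closest general result is that of Rie\ss\ \cite{Riess}. Together with the SYZ theorem \cite{EM,OAI-SYZ}, it gives the conjecture when $\Pic(X)$ contains a nonzero isotropic class, and hence in Picard number at least five. Theorem~\ref{thm:main} places no condition on the Picard lattice. The use of uniruled divisors in the study of $\CH_0(X)$ goes back to Charles, Mongardi and Pacienza \cite{CMP} and to Voisin \cite{Voisin2016}.

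We do not prove the conjecture in codimensions $n+1,\dots,2n-1$, and we do not treat Chern classes or the case $b_2(X)=4$. Theorem~\ref{thm:main} uses three results on Lagrangian fibrations from recent preprints, which are stated in Theorem~\ref{thm:inputs}. Theorem~\ref{thm:criterion} is independent of them, and so is Theorem~\ref{thm:main} for $\mathrm{K3}^{[n]}$-type (Remark~\ref{rem:K3n}).

\section{Vanishing criterion}\label{sec:criterion}

In this section, $\cX\to S$ is a family as in Theorem~\ref{thm:criterion}, with $\cX_0=X$ for a point $0\in S$. We fix $\alpha\in\Pic(X)$ with $q(h,\alpha)=0$. A subscript $0$ always denotes the scheme-theoretic fiber over $0$.

The stack of genus zero stable maps to the fibers of $\cX\to S$ has countably many irreducible components, and each is proper over $S$. No fiber of $\cX\to S$ is uniruled. By (ii), there is therefore a component whose general member has domain $\PP^1$ and whose curves sweep out a prime divisor $\cD\subset\cX$ dominating $S$. We cover this component by a variety projective over $S$, cut by general hyperplanes if necessary, and resolve singularities. This gives a smooth irreducible variety $\cM$ of dimension $2n-1$, projective and flat over $S$, and a family of stable maps
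\[\cM\xleftarrow{\ p\ }\cU\xrightarrow{\ \ev\ }\cX\]
over $S$. The general fiber of $p$ is $\PP^1$, and $\ev$ is generically finite onto $\cD$. The variety $\cU$ is integral and normal.

By (i), the cohomology class of $\cD_s$ is a positive multiple of $h$ for very general $s$, hence for all $s$. Specialization commutes with proper pushforward \cite[Proposition~10.1]{Fulton}, so
\begin{equation}\label{eq:sweep}
\ev_*[\cU_0]=c\,h\quad\text{in }\Pic(X)_\QQ,\qquad c>0.
\end{equation}

\begin{lemma}\label{lem:correction}
There are a Cartier divisor $V$ on $\cU$, supported on $\cU_0$, and a line bundle $A$ on $\cM_0$ such that
\[\ev^*\alpha\otimes\cO_\cU(V)|_{\cU_0}\cong p^*A.\]
\end{lemma}

\begin{proof}
We work over a small disc in $S$ around $0$, where $\alpha$ extends to a topological cohomology class on $\cX$. For very general $s$ in this disc, (i) implies that the class of every curve in $\cX_s$ is a multiple of $q(h,-)$. Hence $\alpha$ has degree zero on all curves in $\cX_s$. In particular, it has total degree zero on every fiber of $p$.

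Let $m\in\cM_0$ and $C\coloneqq p^{-1}(m)$. Each node $\nu$ of $C$ divides it into two connected subcurves $C'_\nu$ and $C''_\nu$. We label them so that
\[d_\nu\coloneqq\deg(\ev^*\alpha|_{C'_\nu})=-\deg(\ev^*\alpha|_{C''_\nu})\ge0.\]
Near $\nu$, the family has an equation $xy=t_\nu$, where $t_\nu$ is a nonzero holomorphic function on a neighborhood of $m$ in $\cM$, and $C'_\nu$ is the branch $y=0$. We define a Cartier divisor $V_\nu$ on a neighborhood of $C$ by the equation $y$ near $\nu$, the equation $t_\nu$ along the rest of $C'_\nu$, and the equation $1$ along the rest of $C''_\nu$. It has degree $1$ on the component of $C''_\nu$ through $\nu$, degree $-1$ on the component of $C'_\nu$ through $\nu$, and degree $0$ on all other components. Near $C$, we set
\[V\coloneqq\sum_\nu d_\nu V_\nu.\]

Suppose that $d_\nu>0$. At every point of $\{t_\nu=0\}$ near $m$, the node $\nu$ persists, and $\alpha$ has degree $d_\nu$ on one of its sides. So $\{t_\nu=0\}$ has no point over a very general $s$, and it is contained in $\cM_0$ as a set. Thus, $V$ is supported on $\cU_0$. The nodes of a nearby fiber are the nodes $\nu$ with $t_\nu=0$, and they have the same numbers $d_\nu$. Hence the local definitions of $V$ agree, and we may extend $V$ by zero to $\cU$. The result is a combination of irreducible components of $\cU_0$. It is an algebraic Cartier divisor, since this can be checked on completed local rings.

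For $\mu\ne\nu$, the two components through $\mu$ lie on the same side of $\nu$, so $V_\mu$ has degree zero on both $C'_\nu$ and $C''_\nu$. It follows that $L\coloneqq\ev^*\alpha\otimes\cO_\cU(V)|_{\cU_0}$ has degree zero on both sides of every node. As $C$ is a tree of rational curves, $L$ has degree zero on each component. Therefore $L|_C\cong\cO_C$ and $\rH^1(C,L|_C)=0$. By cohomology and base change, $A\coloneqq p_*L$ is a line bundle on $\cM_0$ and $p^*A\to L$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The Cartier divisor $\cU_0$ is principal in a neighborhood of the support of $V$. Commutativity of intersections of Cartier divisors \cite[Theorem~2.4 and Proposition~2.3(e)]{Fulton} gives
\begin{equation}\label{eq:vertical}
c_1(\cO_\cU(V))\cap[\cU_0]=\cU_0\cdot[V]=0\quad\text{in }\CH_{2n-2}(\cU_0).
\end{equation}
Since $p$ is flat, we have $[\cU_0]=p^*[\cM_0]$. By Lemma~\ref{lem:correction} and \eqref{eq:vertical},
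\[c_1(\ev^*\alpha)^{2n-1}\cap[\cU_0]=c_1(p^*A)^{2n-1}\cap[\cU_0]=p^*\bigl(c_1(A)^{2n-1}\cap[\cM_0]\bigr).\]
The right-hand side vanishes because $\dim(\cM_0)=2n-2$. Pushing forward to $X$ and using \eqref{eq:sweep}, we get $h\cdot\alpha^{2n-1}=0$ in $\CH_0(X)_\QQ$, hence in $\CH_0(X)$.
\end{proof}

\begin{remark}
Equation~\eqref{eq:vertical} can fail for a single component of $\cU_0$, so the whole limit cycle must be kept. It is an elementary counterpart of the vanishing of reduced virtual classes on boundary divisors, which Pandharipande and Yin \cite{PY} use to obtain Chow relations for K3 surfaces.
\end{remark}

\section{Uniruled divisors from two fibrations}\label{sec:uniruled}

This section supplies the families required by Theorem~\ref{thm:criterion}. We assume that $n\ge2$.

\begin{proposition}\label{prop:uniruled}
Let $X$ be a projective hyper-K\"ahler manifold with $b_2(X)\ge5$, and let $h\in\Pic(X)$ be ample. Then a positive multiple of $h$ satisfies the assumptions of Theorem~\ref{thm:criterion}.
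\end{proposition}

Deformations with two transverse Lagrangian fibrations appear in \cite{KV-round}, \cite{HS} and \cite[Proposition~3.1]{Liu}. We need such a deformation which keeps the given polarization, and for which the two fibrations have large intersection number. The device of deforming a reducible stable map that has no excess deformations is familiar from K3 surfaces \cite{BHT,LL}.

We use the following results.

\begin{theorem}\label{thm:inputs}
Let $Y$ be a projective hyper-K\"ahler manifold of dimension $2n$.
\begin{enumerate}
\item A multiple of any nonzero nef isotropic class in $\Pic(Y)$ defines a Lagrangian fibration \textup{\cite[Theorem~1.2]{EM}, \cite{OAI-SYZ}}.
\item The base of a Lagrangian fibration of $Y$ is $\PP^n$ \textup{\cite{OAI-base}}.
\item Its fiber over a general point of any prime divisor of the base is not multiple \textup{\cite{KV-multiple}, \cite[Theorem~1.1]{Kim}}.
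\end{enumerate}
\end{theorem}

A short proof of the step from quotient singularities to $\PP^n$ in (b) is given in \cite[Theorem~1.2]{Liu}.

\subsection{Rulings}

Let $Y$ be a projective hyper-K\"ahler manifold of dimension $2n$, and let $\Mbar(Y)$ be the stack of unmarked genus zero stable maps to $Y$. Let $D\subset Y$ be a uniruled prime divisor.

For a smooth variety $T$, every holomorphic $2$-form on $\PP^1\times T$ is pulled back from $T$. Hence a family of rational curves covering $D$ is tangent to the kernel of $\sigma|_{D_{\mathrm{reg}}}$, which has rank one. So these curves are the general leaves of a foliation on $D$. Since $Y$ is not uniruled, their normalizations are the general members of an irreducible component $M_D\subset\Mbar(Y)$ of dimension $2n-2$. We call $M_D$ the \emph{ruling} of $D$ and denote its universal curve by $U_D$. Over a dense open subset of $M_D$, the pullback of $\sigma$ to $U_D$ comes from a nondegenerate $2$-form on $M_D$ (cf.~\cite{AV15,CMP}).

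\begin{lemma}\label{lem:rulings}
Let $R\in M_D$ be very general.
\begin{enumerate}
\item $R$ avoids any given closed subset of codimension at least three in $Y$.
\item Let $D'\ne D$ be a uniruled prime divisor. The fiber of $U_D\times_YU_{D'}\to M_D$ over $R$ is finite, and its image in $M_{D'}$ avoids any given countable union of proper closed subsets.
\end{enumerate}
\end{lemma}

\begin{proof}
On any subvariety of $U_D$ dominating $M_D$, the pullback of $\sigma$ has generic rank $2n-2$. Its image in $Y$ therefore has dimension at least $2n-2$, which proves (a).

For (b), it suffices to show that an irreducible component $T$ of $U_D\times_YU_{D'}$ which dominates $M_D$ has dimension $2n-2$ and dominates $M_{D'}$. Let $\Sigma$, $\Sigma'$ and $Z$ be its images in $U_D$, $U_{D'}$ and $Y$. As $D\ne D'$, all three have dimension at most $2n-2$. The form $\sigma$ has generic rank $2n-2$ on $\Sigma$, hence on $Z$, and hence on $\Sigma'$. Thus, $\Sigma$ and $\Sigma'$ are generically finite over $Z$, and $\dim(T)=2n-2$.

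Let $T'$ be the image of $\Sigma'$ in $M_{D'}$. After a generically finite base change over $T'$, a dense open subset of $\Sigma'$ lies in a trivial $\PP^1$-bundle mapping to $Y$. So the rank of $\sigma$ on $\Sigma'$ is at most $\dim(T')$, and $T'=M_{D'}$.
\end{proof}

\subsection{Two transverse fibrations}

We now fix $(X,h)$ as in Proposition~\ref{prop:uniruled} and set $\Lambda\coloneqq\rH^2(X,\ZZ)$. The K\"ahler cone of a deformation of $X$ is a connected component of the complement, in the positive cone, of the hyperplanes orthogonal to the monodromy birationally minimal (MBM) classes of type $(1,1)$ \cite[Theorem~6.2]{AV15}. Since $b_2(X)\ge5$, there is an integer $N$ such that every primitive MBM class $\delta$ satisfies $-N\le q(\delta)<0$ \cite{AV20}.

\begin{lemma}\label{lem:plane}
There are a rational number $t\ge2(n+2)q(h)$, a primitive class $v\in h^\perp\subset\Lambda$ with $q(v)=-t^2q(h)$, and a polarized deformation $(Y,h)$ of $(X,h)$ such that
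\begin{enumerate}
\item $\Pic(Y)_\QQ=\QQ h\oplus\QQ v$, and
\item the K\"ahler cone of $Y$ is its whole positive cone.
\end{enumerate}
\end{lemma}

\begin{proof}
By Meyer's theorem, $\Lambda_\QQ$ is isotropic, so it is spanned by isotropic vectors. Choose one of the form $h+w$ with $w\in h^\perp_\QQ$. Then $w$ is a rational point of the smooth affine quadric
\[Q\coloneqq\{w\in h^\perp_\QQ\mid q(w)=-q(h)\}.\]
For a sufficiently large prime $p$, the space $h^\perp\otimes\QQ_p$ contains a hyperbolic plane, so $Q(\QQ_p)$ is unbounded. By weak approximation, $Q(\QQ)$ is $p$-adically unbounded. For $w\in Q(\QQ)$, let $t>0$ be such that $v\coloneqq tw$ is a primitive vector of $\Lambda$. The number $tq(h)$ is a positive integer, because its square is $-q(h)q(v)$. We can make it divisible by any power of $p$. In particular, we may assume that $t\ge2(n+2)q(h)$ and $t>Nq(h)^2$.

Set $\Pi\coloneqq\QQ h\oplus\QQ v$. For $x\in\Pi\cap\Lambda$, we have $q(h)x-q(x,h)h\in\ZZ v$. Hence
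\begin{equation}\label{eq:lattice}
x=\frac{ah+bv}{q(h)}\quad\text{with }a,b\in\ZZ,\qquad q(x)=\frac{a^2-t^2b^2}{q(h)}.
\end{equation}
If $q(x)<0$, then $t|b|-|a|\ge1/q(h)$ and $t|b|+|a|\ge t$. Thus $q(x)\le-t/q(h)^2<-N$, and $\Pi$ contains no MBM class.

The space $\Pi^\perp$ has signature $(2,b_2(X)-4)$. Its period domain has positive dimension and meets both components of the period domain of $h^\perp$. Take a very general point of it in the component containing the period of $X$. By surjectivity of the period map, it is the period of a marked deformation $Y$ of $X$ with $\Pic(Y)_\QQ=\Pi$ and with $h$ in the positive cone. As $Y$ has no MBM class of type $(1,1)$, (b) holds and $h$ is ample. Finally, in a component of the marked moduli space, the locus where $h$ is ample is connected \cite[Section~7]{Markman}.
\end{proof}

The classes $th+v$ and $th-v$ are nef and isotropic on $Y$. By Theorem~\ref{thm:inputs}, they define Lagrangian fibrations $\pi_\pm\colon Y\to\PP^n$. By \eqref{eq:lattice}, the pullbacks of the hyperplane class are
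\[\ell_\pm=b_\pm(th\pm v),\qquad b_\pm\ge1/q(h).\]
Since $\ell_++\ell_-$ is ample, $(\pi_+,\pi_-)\colon Y\to\PP^n\times\PP^n$ is finite and surjective. A curve $R$ contracted by $\pi_\pm$ satisfies
\begin{equation}\label{eq:degrees}
v\cdot R=\mp t\,(h\cdot R),\qquad \ell_\mp\cdot R=2tb_\mp(h\cdot R)\ge4(n+2)(h\cdot R).
\end{equation}
Let $\Delta_\pm\subset\PP^n$ be the divisorial part of the set of critical values of $\pi_\pm$, with its reduced structure. Let $\mathfrak D_\pm$ be the set of reduced preimages under $\pi_\pm$ of its irreducible components.

\begin{lemma}\label{lem:discriminant}
We have $\deg(\Delta_\pm)\ge n+2$. Every $D\in\mathfrak D_\pm$ is a uniruled prime divisor, and the curves of its ruling are contracted by $\pi_\pm$.
\end{lemma}

\begin{proof}
We omit the sign. By \cite{Bakker}, the period map of $\pi$ is constant or generically finite. In the first case, the moduli part of the canonical bundle formula is trivial. Hence $K_{\PP^n}+\sum_jc_j\Delta_j\equiv0$, where the $\Delta_j$ are the components of $\Delta$ and $c_j<1$. In the second case, the set of regular values of $\pi$ carries a polarized variation of Hodge structure with generically finite period map, so it is of log general type \cite{Zuo}. Pushing forward from a log resolution, we see that $K_{\PP^n}+\Delta$ is big. In both cases, $\deg(\Delta)>n+1$.

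By Lemma~\ref{lem:plane}(b), every effective divisor on $Y$ lies in the closure of the positive cone. An irreducible component $D$ of $\pi^{-1}(\Delta_j)$ is a divisor orthogonal to $\ell$, so its class is proportional to $\ell$. It has degree zero on all curves in the fibers of $\pi$. As the fibers are connected, $D$ contains every fiber that it meets. Thus, $D=\pi^{-1}(\Delta_j)$ as a set.

By \cite[Theorems~1.3 and~1.4]{HO}, the fiber over a general point of $\Delta_j$ is either covered by rational curves or a multiple of a smooth variety. Theorem~\ref{thm:inputs}(c) excludes the second alternative.
\end{proof}

\begin{lemma}\label{lem:points}
Let $D\in\mathfrak D_\pm$, and let $f\colon\PP^1\to R\subset Y$ be a general member of its ruling. There is $D'\in\mathfrak D_\mp$ such that $f^{-1}(D')$ has at least $h\cdot R+2$ distinct points.
\end{lemma}

\begin{proof}
By symmetry, we may assume that $D\in\mathfrak D_+$. Set $\varphi\coloneqq\pi_-\circ f$, and let $k$ be the number of points of $\varphi^{-1}(\Delta_-)$. Since $(\pi_+,\pi_-)$ is finite and surjective, $\pi_-(D)=\PP^n$, and $D\cap\pi_-^{-1}(\operatorname{Sing}\Delta_-)$ has codimension at least three in $Y$. By Lemma~\ref{lem:rulings}(a), the image of $\varphi$ avoids $\operatorname{Sing}\Delta_-$.

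We can therefore choose an $(n-1)$-dimensional polydisc $T\subset M_D$ through $R$ with the following properties. The induced map $\Phi\colon\PP^1\times T\to\PP^n$ avoids $\operatorname{Sing}\Delta_-$, its Jacobian is not identically zero on $\PP^1\times\{R\}$, and $\Phi^{-1}(\Delta_-)_{\mathrm{red}}$ consists of $k$ disjoint sections. Pulling back logarithmic $n$-forms and restricting to $\PP^1\times\{R\}$ gives a nonzero map
\[\varphi^*\cO_{\PP^n}(K_{\PP^n}+\Delta_-)\longrightarrow\cO_{\PP^1}(k-2).\]
Write $d\coloneqq\deg(\Delta_-)$. Then $k\ge(d-n-1)(\ell_-\cdot R)$. The divisor $\Delta_-$ has at most $d$ components, and $d\ge n+2$. By \eqref{eq:degrees}, the preimage of one of them has at least
\[\frac{d-n-1}{d}\,(\ell_-\cdot R)\ge\frac{\ell_-\cdot R}{n+2}\ge4(h\cdot R)\ge h\cdot R+2\]
points.
\end{proof}

\subsection{A tree of rational curves}

The sets $\mathfrak D_\pm$ are finite and nonempty. Iterating Lemma~\ref{lem:points}, we find distinct divisors $D_i$, indexed by $i\in\ZZ/2r\ZZ$, which belong alternately to $\mathfrak D_+$ and $\mathfrak D_-$ and have the following property. If $R_i$ is a general member of the ruling of $D_i$ and $d_i\coloneqq h\cdot R_i$, then at least $d_i+2$ points of the normalization of $R_i$ map to $D_{i+1}$.

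\begin{lemma}\label{lem:tree}
A very general member of $M_{D_1}$ is a component of a genus zero stable map $f\colon C\to Y$ without contracted components such that
\begin{enumerate}
\item $f_*[C]$ is a positive multiple of $q(h,-)$ in $\rH_2(Y,\QQ)$, and
\item $\Mbar(Y)$ has dimension at most $2n-2$ at $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build $C$ as a rooted tree, starting from the given curve. A component is of \emph{type} $i$ if it is a member of $M_{D_i}$. A point of such a component is \emph{free} if it maps to $D_{i+1}$ and is not yet a node. At a free point, we may attach a component of type $i+1$. By Lemma~\ref{lem:rulings}(b), every component obtained in this way is very general in its ruling.

Set $P\coloneqq\prod_id_i$. We begin with a chain having one component of each type. We then attach components for as long as possible, subject to the condition that the number $y_i$ of components of type $i$ satisfies $y_id_i\le P$ for all $i$.

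When the process stops, choose $i$ so that $y_{i+1}d_{i+1}$ is minimal. If $y_{i+1}d_{i+1}<P$, no component of type $i$ has a free point. Each of them then carries at least $d_i+1$ children, so
\[y_{i+1}d_{i+1}\ge y_{i+1}\ge(d_i+1)y_i>y_id_i,\]
contrary to the choice of $i$. Thus, $y_id_i=P$ for all $i$. The signs in \eqref{eq:degrees} alternate, so $v\cdot f_*[C]=0$. Together with Lemma~\ref{lem:plane}(a), this proves (a).

For (b), let $M$ be an irreducible component of $\Mbar(Y)$ through $f$. Suppose that a node of $C$ is smoothed in $M$, and let $R\subset D_i$ and $R'\subset D_{i+1}$ be the two curves meeting there. Then both lie in the image $W\subset Y$ of one irreducible component of the universal curve over $M$. The variety $W$ is irreducible and uniruled. There are only countably many varieties of this form, and $R$ and $R'$ are very general in their rulings. Hence $W\supset D_i\cup D_{i+1}$, so $W=Y$, which is impossible.

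It follows that all stable maps near $f$ have the same dual tree as $f$. A very general point of a ruling lies on no other component of $\Mbar(Y)$, so each component of $C$ deforms inside its ruling. By Lemma~\ref{lem:rulings}(b), only finitely many of these stable maps have the same root as $f$. Therefore, the map to $M_{D_1}$ recording the root is quasi-finite at $f$, which proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniruled}]
Embed the polarized deformations of $(X,h)$ by a fixed large multiple of $h$. They are parameterized by a smooth connected open subset of a Hilbert scheme, whose very general point has Picard number one. Choose an irreducible curve in it through $X$, $Y$ and a point of Picard number one, and let $S$ be its normalization. The resulting family $\cX\to S$ satisfies Theorem~\ref{thm:criterion}(i).

Let $f$ be as in Lemma~\ref{lem:tree}. We apply the dimension count of \cite{Ran} and \cite[Proposition~3.1]{CMP}. At $f$, the space of stable maps to the fibers of the Kuranishi family of $Y$ has dimension at least
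\[(2n-3)+\dim\Def(Y)=(2n-2)+\dim\Def(Y,h).\]
By Lemma~\ref{lem:tree}(a), it lies over the smooth hypersurface $\Def(Y,h)$. Its base change to $S$ thus has dimension at least $2n-1$ at $f$. By Lemma~\ref{lem:tree}(b), $f$ lies on an irreducible component of $\Mbar(\cX/S)$ that dominates $S$.

Take an irreducible component of its universal curve which contains the root of $C$, and let $\cW\subset\cX$ be its image. Then $\cW$ is irreducible and flat over $S$, and its general fiber is covered by rational curves. For fixed $S$, there are only countably many varieties of this form. Since the root is very general, the fiber of $\cW$ in $Y$ contains $D_1$. By flatness, the general fiber of $\cW$ has dimension at least $2n-1$. It is therefore a divisor with uniruled components, and Theorem~\ref{thm:criterion}(ii) holds.
\end{proof}

\section{Zero-cycles on hyper-K\"ahler manifolds}\label{sec:zero-cycles}

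It remains to show that the relations of Theorem~\ref{thm:criterion} generate all numerical relations among divisors in top degree.

\begin{lemma}\label{lem:polynomial}
Let $(E,q)$ be a nondegenerate quadratic space over $\QQ$ of dimension at least two, and let $\mathcal A\subset E$ be Zariski dense. Let $F$ be a homogeneous polynomial of degree $2n$ on $E$. Assume that $dF_\alpha(h)=0$ for all $h\in\mathcal A$ and $\alpha\in h^\perp$. Then $F$ is a multiple of $q^n$.
\end{lemma}

\begin{proof}
The hypersurface $\{(\alpha,h)\mid q(\alpha,h)=0\}\subset E_\CC\times E_\CC$ is irreducible, and its part with $h\ne0$ is a vector bundle over $E_\CC\setminus\{0\}$. So the rational pairs with $h\in\mathcal A$ are Zariski dense in it, and $dF_\alpha$ vanishes on $\alpha^\perp$ for every $\alpha\in E_\CC$. For $\xi\in\mathfrak{so}(E_\CC,q)$, we have $\xi\alpha\in\alpha^\perp$. Hence $F$ is invariant under $\mathrm{SO}(E_\CC,q)$, whose ring of invariants is $\CC[q]$.
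\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The degree-zero part of $\CH_0(X)$ is divisible and torsion-free. For a fixed ample class $h_0$, there is thus a unique class $o_X$ of degree one with $h_0^{2n}=\deg(h_0^{2n})\,o_X$, and we may work with rational coefficients. The theorem is clear in Picard number one, and it is \cite{BV} when $n=1$. So we assume that $n\ge2$ and that $E\coloneqq\Pic(X)_\QQ$ has dimension at least two. Then $b_2(X)\ge4$, hence $b_2(X)\ge5$.

By Proposition~\ref{prop:uniruled} and Theorem~\ref{thm:criterion}, we have $h\cdot\alpha^{2n-1}=0$ for every ample $h\in E$ and every $\alpha\in h^\perp$. Let $\lambda\colon\CH_0(X)_\QQ\to\QQ$ be a linear form with $\lambda(o_X)=0$, and set $F(\alpha)\coloneqq\lambda(\alpha^{2n})$. Then
\[dF_\alpha(h)=2n\,\lambda(h\cdot\alpha^{2n-1}),\]
so $F$ is a multiple of $q^n$ by Lemma~\ref{lem:polynomial}. Since $F(h_0)=0$ and $q(h_0)>0$, we get $F=0$. As $\lambda$ is arbitrary, $\alpha^{2n}\in\QQ\,o_X$ for all $\alpha\in E$. By polarization, every product of $2n$ divisors lies in $\QQ\,o_X$, and its coefficient is its degree.
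\end{proof}

\begin{remark}\label{rem:K3n}
Only a Zariski dense set of ample classes is needed above. For $\mathrm{K3}^{[n]}$-type, \cite[Theorem~1.1]{CMP} provides uniruled divisors outside finitely many components of the moduli spaces of polarized manifolds, hence for every primitive ample class of sufficiently large square. In that case, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:criterion} and \cite{CMP} without Section~\ref{sec:uniruled}.
\end{remark}

\end{document}
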